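# Gaussian free field limit for the potential of random walk in Dirichlet random environment in dimension $d\ge3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the random walk in an i.i.d. Dirichlet environment on $\mathbb Z^d$, $d\ge3$, with zero mean drift. The walk is not reversible and its invariant measure is not explicit. We prove that the logarithm of this measure, the analogue of Sinai's potential, converges after rescaling to a Gaussian free field. The limiting covariance is twice the Green function of the homogenized walk. No condition is imposed on the size of the weights, so the result covers arbitrarily strong disorder and every value of the trap exponent $\kappa$. The proof rests on an exact integration by parts formula, which expresses the correlations of the potential through hitting probabilities.

## Introduction

Much is now known about random walks in i.i.d. environments that are transient in some direction. For Dirichlet environments, Poudevigne [13] and Perrel [12] obtained stable limit theorems governed by traps. For uniformly elliptic environments, a recent preprint [11] proves that such walks are ballistic. Without directional transience, the available results mostly concern weak disorder [4] or balanced environments [6].

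In dimension one, the latter regime is understood through a single object, the logarithm of the invariant measure. Up to its sign and a local term, this is Sinai's potential [19], and it rescales to a Brownian motion. In higher dimension the invariant measure is a non-local function of the environment, and its existence is a problem in itself. Sabot [15] and Bouchet [3] solved this problem for Dirichlet environments in dimension $d\ge3$. Their results do not describe the spatial structure of the measure.

This paper determines that structure: the potential rescales to the Gaussian free field. The limit is the true, Markovian free field, even for anisotropic weights. By comparison, correctors of reversible models converge in general to non-Markovian variants [1, 8]. To my knowledge, no such limit was known for a non-reversible, unbalanced i.i.d. environment with zero drift.

The scheme of the proof, a random walk representation of covariances followed by homogenization, is that of Naddaf and Spencer [9] for gradient fields. Both steps have to be supplied here.

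The representation comes from a generalized inverse Gaussian conditional law. Laws of this type appear in dimension one in Matsumoto and Yor [7], and in the Schrödinger representations of the vertex-reinforced jump process and of its non-reversible version [16, 17]. I also recall an identity of this family in a preprint of Perrel and Sabot on planar Dirichlet environments. I therefore claim no priority for the conditional law, which is proved below.

For homogenization we need a rate, under no moment condition, so the criterion of [20] does not suffice. We use a variance estimate in the manner of Gloria and Otto [5], and a time change in the spirit of [3]. The last step is Stein's argument, as in [10].

We make no claim about other i.i.d. laws, about $d=2$, or about non-zero drift.

## 1. Description of the model and known results

### 1.1 Dirichlet environment

**Notation.** Edges $e=(\underline e,\overline e)$ are the directed nearest-neighbour edges of $\mathbb Z^d$. We write $\nabla_ef=f(\overline e)-f(\underline e)$ and $\langle f,g\rangle=\sum_xf(x)g(x)$. The norm $|\cdot|$ is the supremum norm, $B_n=\{x\in\mathbb Z^d:|x|\le n\}$, and $\theta_x$ is the shift of environments.

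**Environments.** Let $e_1,\dots,e_d$ be the canonical basis and $e_{i+d}=-e_i$. Fix $\alpha_1,\dots,\alpha_{2d}>0$, and put $\alpha_e=\alpha_i$ when $\overline e-\underline e=e_i$. Throughout, we assume
$$d\ge3,\qquad d_\alpha:=\sum_i\alpha_ie_i=0,$$
that is, $\alpha_i=\alpha_{i+d}$. Constants may depend on $d$ and $\alpha$.

Let $(W_e)$ be independent with laws $\Gamma(\alpha_e,1)$, and set
$$W_x=\sum_{\underline e=x}W_e,\qquad \omega(e)=W_e/W_{\underline e},\qquad \partial_e=W_e\frac{\partial}{\partial W_e}.$$
Then $\omega$ is the Dirichlet environment with weights $\alpha$, and it is independent of $(W_x)$. The walk in $\omega$ is the jump chain of the generator
$$\mathcal Lf(x)=\sum_{\underline e=x}W_e\nabla_ef .$$

**Green functions.** Let $G_U$ be the Green function of the walk killed on leaving $U\subset\mathbb Z^d$, and let $g_U(x,y)=G_U(x,y)/W_y$. For $x\in U$, set
$$\gamma_x^U=1/g_U(x,x),\qquad h_x^U(y)=\gamma_x^Ug_U(y,x).$$
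Thus $h^U_x(y)$ is the probability of hitting $x$ from $y$ before leaving $U$, and $\mathcal Lh_x^U=-\gamma_x^U\mathbf 1_x$ on $U$. We omit $U$ when $U=\mathbb Z^d$.

### 1.2 Known results

We use two facts on Dirichlet environments, from [14] (see also [18]).

**Time reversal.** Consider a finite strongly connected graph on which incoming and outgoing weights balance at each vertex. Then the time reversal of the Dirichlet environment is the Dirichlet environment with reversed weights. Parallel edges are allowed, as one sees by subdividing the edges.

**Transience.** For $0\le s<\kappa:=2\sum_i\alpha_i-\max_{j\le d}(\alpha_j+\alpha_{j+d})$,
$$\mathbb E[G(0,0)^s]<\infty.\tag{1}$$

We also use the Sobolev inequality on $\mathbb Z^d$ and the Sobolev–Poincaré inequality on boxes, with exponent $2^*=2d/(d-2)$. Finally, $\log W_e$ is log-concave, so it satisfies a Poincaré inequality [2]. By the Efron–Stein inequality, every bounded $F$ that is smooth in each weight satisfies
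$$\operatorname{Var}F\le C\sum_e\mathbb E|\partial_eF|^2.\tag{2}$$

## 2. Main results

### 2.1 Limit theorem

**Theorem 1.** *Assume $d\ge3$ and $d_\alpha=0$.*

*(i) Up to a constant factor, there is a unique positive measurable function $m(\omega)$ such that $m_x=m(\theta_x\omega)$ almost surely satisfies $\sum_ym_y\omega(y,x)=m_x$. The variable $\log m$ has all moments.*

*(ii) There is a positive definite diagonal matrix $A$ such that, for every $f\in C_c^\infty(\mathbb R^d)$,*
$$\frac1{N^{1+d/2}}\sum_{x\in\mathbb Z^d}f\Big(\frac xN\Big)\big(\log m_x-\mathbb E\log m\big)\ \xrightarrow[N\to\infty]{(d)}\ \mathcal N\Big(0,\ 2\int f\,(-\nabla\cdot A\nabla)^{-1}f\Big).$$

By linearity, the convergence is joint in $f$. The operator $\nabla\cdot A\nabla$ is the homogenized generator of a time change of the walk (Proposition 10). When $\kappa>1$, uniqueness shows that $m$ is proportional to Sabot's invariant density for the environment viewed from the particle. When $\kappa\le1$, $m$ is not integrable [15], and the theorem still holds.

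### 2.2 Integration by parts

Let $U$ be finite. Let $\pi_U$ equal $1$ outside $U$ and satisfy $\sum_y\pi_U(y)W(y,x)=\pi_U(x)W_x$ for $x\in U$. Explicitly,
$$\pi_U(x)=\sum_{e\text{ entering }U}W_e\,g_U(\overline e,x),\qquad x\in U.$$
Define the potential and the reversed rates by
$$\phi_U=\log\pi_U,\qquad \check W(y,x)=\frac{\pi_U(x)W(x,y)}{\pi_U(y)}.$$
A check marks quantities computed from $\check W$. For $x\in U$, put
$$a_x^U=\pi_U(x)\gamma^U_x,\qquad \tau_x^U=\tau(a_x^U,\gamma_x^U),\qquad \mathcal D_x^U=\sum_e(\nabla_eh_x^U)\,\partial_e,$$
where
$$\tau(a,\gamma)=\int_0^\infty\Big(\log\frac a\gamma+2t\Big)e^{-a(e^t-1)-\gamma(e^{-t}-1)}\,dt .$$

**Theorem 2.** *The function $\tau$ is positive and symmetric. For $U$ finite and $x\in U$:*

*(i) If $F$ is a smooth function of finitely many weights, and $\phi_U(x)F$ and $\tau_x^U(\mathcal D_x^UF)_-$ are integrable, then*
$$\mathbb E[\phi_U(x)F]=\mathbb E[\tau_x^U\,\mathcal D_x^UF].$$

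*(ii) $\mathcal D_x^U\phi_U(y)=h_x^U(y)+\check h_x^U(y)$.*

*(iii) $a_x^U$ and $\gamma_x^U$ have the same law, and $\mathbb E[\tau_x^Ua_x^U]=1$.*

### 2.3 Sketch of proof

1. We prove Theorem 2 using a flow of Doob transforms that preserves Lebesgue measure.
2. We enclose the traps in shells on which the stationary flow is nearly elliptic. This bounds hitting probabilities, and Theorem 2 then shows that $\phi_U$ converges at a polynomial rate to a field $\phi$. In the limit,
$$\operatorname{Cov}(\phi(x),\phi(y))=2\,\mathbb E[\tau_xh_x(y)].$$
3. The kernel $\tau_xh_x(y)$ is the Green function of a time-changed walk. We homogenize this walk by showing that its quenched characteristic function concentrates.
4. It follows that linear statistics of $\phi$ asymptotically satisfy the Gaussian integration by parts formula.

## 3. Construction of the potential

### 3.1 Preliminary 1: consequences of time reversal

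**Lemma 3.** *For finite $U$, $\check W$ has the law of $W$. Moreover $\check g_U(y,x)=\pi_U(x)g_U(x,y)/\pi_U(y)$, and $\pi_U,\gamma^U,a^U$ are the same for $W$ and $\check W$.*

*Proof.* Contract $U^c$ to one vertex. The resulting weights are balanced, and $\pi_U$ is invariant for the rates $W$. On this graph $\check W(y,x)=W_y\check\omega(y,x)$. The total rates are independent Gamma variables, independent of $\check\omega$, so time reversal gives the first claim. The others follow by substitution in the equations defining $g_U$ and $\pi_U$. ∎

The next lemma is a version of Sabot's flow argument [14, 15]. Write $\|f\|_*=\|f\|_{\ell^{2d/(d+2)}}$.

**Lemma 4.** *There are $c,C>0$, independent of $U$, such that $\mathbb Ee^{\langle f,\phi_U\rangle}\le C$ for all finitely supported $f$ with $\|f\|_*\le c$. Moreover $\phi_U$ is centred, and $\|\langle f,\phi_U\rangle\|_{L^2}\le C\|f\|_*$ for all finitely supported $f$.*

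*Proof.* Let $F=(-\Delta)^{-1}f$ on $\mathbb Z^d$. By the Sobolev inequality, $\|\nabla F\|_2\le C\|f\|_*$. Since $\nabla_e\phi_U=\log W_e-\log\check W(\overline e,\underline e)$,
$$\langle f,\phi_U\rangle=\tfrac12\sum_e\nabla_eF\,\nabla_e\phi_U=\tfrac12(\xi+\check\xi),\qquad \xi=\sum_{e\text{ touching }U}\nabla_eF\,\log W_e .$$
The variable $\xi$ is centred because the weights are symmetric. By independence, $\mathbb Ee^\xi\le e^{C\|\nabla F\|_2^2}$ when $\|\nabla F\|_2$ is small. Convexity and Lemma 3 conclude the proof. ∎

### 3.2 Preliminary 2: proof of Theorem 2

We drop the indices $U$ and $x$, and freeze the weights of the edges not touching $U$.

**A flow.** For $t\in\mathbb R$, set
$$u_t=1+(e^t-1)h,\qquad W_e^t=W_e\,u_t(\overline e)/u_t(\underline e).$$
The total rates in $U\setminus\{x\}$ are unchanged, and $W_x$ decreases by $(1-e^{-t})\gamma$. Up to conjugation by $u_t$, this is a rank-one change of the generator on $U$. Hence
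$$g^t(y,y')=\frac{u_t(y')}{u_t(y)}\Big(g(y,y')+(e^t-1)\gamma\,g(y,x)g(x,y')\Big).$$
It follows that
$$\gamma^t=e^{-t}\gamma,\quad a^t=e^ta,\quad h^t=\frac{e^th}{u_t},\quad \pi^t=\pi\,u_t\,\big(1+(e^t-1)\check h\big).\tag{3}$$
The formula for $h^t$ gives $(W^t)^s=W^{t+s}$. So this is a flow, with generator $\mathcal D$. The formula for $\pi^t$ proves (ii).

**The flow preserves Lebesgue measure in the coordinates $\log W_e$.** Let $U'=U\setminus\{x\}$. The function $h$ depends only on the edges with $\underline e\in U'$, and for these $\partial_eh=g_{U'}(\cdot,\underline e)W_e\nabla_eh$. The divergence of $\mathcal D$ is therefore
$$\sum_en_e\nabla_eh-\sum_{y\in U'}g_{U'}(y,y)\mathcal Lh(y),\qquad n_e=W_e\,g_{U'}(\overline e,\underline e).$$
The second sum vanishes by harmonicity. For $y\in U'$, the sums of $n_e$ over the edges leaving $y$ and over those entering $y$ both equal $W_yg_{U'}(y,y)-1$. So the first sum vanishes too.

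**The law along an orbit.** In these coordinates the weights have density proportional to $\exp\sum_e(\alpha_e\log W_e-W_e)$. Along the flow, $\sum\alpha_e\log W_e$ is constant because $\alpha$ is balanced, while $\sum W_e$ changes by $(e^t-1)a+(e^{-t}-1)\gamma$.

By (3), the flow translates $s=\phi(x)/2$ and preserves $a\gamma$. Lebesgue measure is thus the product of $ds$ and a measure on orbits. Conditionally on the orbit, $s$ has the even density
$$\nu(s)\propto e^{-a-\gamma}=\exp\big(-2\sqrt{a\gamma}\,\cosh s\big).$$

**Conclusion.** By definition, $\tau=\nu(s)^{-1}\int_s^\infty2r\,\nu(r)\,dr$, which is positive and even in $s$. Write $F(s)=F(0)+\int_0^sF'$ and apply Tonelli's theorem to the positive and negative parts of $F'$. This gives $\int2sF\nu=\int\tau F'\nu$, which is (i).

The symmetry $s\mapsto-s$ exchanges $a$ and $\gamma$. Finally,
$$\int\tau a\,\nu=\int2sa\,\nu=\int s(a-\gamma)\nu=-\int s\nu'=1.\qquad∎$$

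Set $\Lambda_x^U=1+a^U_x+\gamma^U_x+|\log a^U_x|+|\log\gamma^U_x|$. We have $W_x/G(x,x)\le\gamma_x^U\le W_x$. By (1) and Theorem 2(iii), all moments of $\Lambda_x^U$ are bounded uniformly in $U$ and $x$. We show in the Appendix that
$$c\Lambda^{-2}\le\tau\le C\Lambda^2,\qquad |a\partial_a\log\tau|+|\gamma\partial_\gamma\log\tau|\le C\Lambda^5.\tag{4}$$

### 3.3 Shells around the traps

In this subsection $U$ is finite, and constants do not depend on it. Let $z_e=\pi_U(\underline e)W_e$. This flow is balanced at each vertex of $U$.

**Lemma 5.** *For all $\epsilon\in(0,1/20]$ and $K>0$, there are $R\ge2$ and $C$ such that the following event $\mathcal S_n$ has probability at least $1-Cn^{-K}$. For every $x\in\mathbb Z^d$ there is a sphere $S(x)=\{y:|y-x|=r\}$, with $R\le r\le2R$, such that every edge touching $S(x)$ satisfies*
$$(n+|x|)^{-\epsilon}\le z_e\le(n+|x|)^{\epsilon}.$$

We call $S(x)$ the *shell* of $x$.

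*Proof.* Fix $x$, and put $t=\log(n+|x|)$ and $K'=K+d$. The uniform probability on $B_b$ has $\|\cdot\|_*$-norm tending to $0$ as $b\to\infty$. By Lemma 4, we can fix $b$ such that the average of $\phi_U$ on any translate of $B_b$ exceeds $\epsilon t/2$ in modulus with probability at most $Ce^{-K't}$.

Call $e$ bad if $|\log W_e|$ or $|\log\check W_e|$ exceeds $\epsilon t/(8db)$. Each of the families $W$ and $\check W$ is independent. Hence there is $J$, not depending on $R$, such that $x+B_{3R}$ contains more than $J$ bad edges with probability at most $C_Re^{-K't}$.

Take $R$ large compared with $Jb$. Outside an event of probability $Ce^{-K't}$, all the above averages near $x$ are small, and some sphere with radius in $[R,2R]$ is at distance more than $b+2$ from all bad edges. For $y$ within distance $1$ of this sphere, comparing $\phi_U(y)$ with the average on $y+B_b$ gives $|\phi_U(y)|\le3\epsilon t/4$. The sphere is then a shell. Sum the failure probabilities over $x$. ∎

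**Lemma 6.** *On $\mathcal S_n$, for all $x\in U$ and $s\in(0,1]$,*
$$\#\{y\in B_n:\ |y-x|>2R,\ h_x^U(y)\ge s\}\le C\,(n^\epsilon a^U_x/s)^{d/(d-2)}.\tag{5}$$
*Moreover, $a_x^U\ge cn^{-\epsilon}$ if $x$ lies on the shell of a point of $B_n$.*

*Proof.* Write $h=h_x^U$ and $H(t)=\int_0^t(r\wedge s)\,dr$. Since $0\le H''\le1$,
$$\nabla_eH(h)\ge(h(\underline e)\wedge s)\nabla_eh+\tfrac12\big(\nabla_e(h\wedge s)\big)^2.$$
Multiply by $z_e$ and sum. The left side gives $0$ because $z$ is balanced, so
$$\sum_ez_e\big(\nabla_e(h\wedge s)\big)^2\le2s\,a^U_x .$$

Let $F(y)=\max_{S(y)}(h\wedge s)$. Shells are connected. Two shells meet whenever their centres differ by $je_i$ with $R\le j\le2R$. In particular, $S(y)$ and $S(y+e_i)$ both meet $S(y+2Re_i)$. Therefore
$$\sum_e(n+|\underline e|)^{-\epsilon}(\nabla_eF)^2\le Cs\,a^U_x.$$

By the Sobolev–Poincaré inequality, for $L\ge n$ the averages of $F$ on $B_L$ and $B_{2L}$ differ by at most $C(L^{2-d+\epsilon}sa^U_x)^{1/2}$. As $F$ has finite support, summing over $L=2^jn$ bounds its average on $B_n$. The same inequality on $B_n$ then gives
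$$\|F\|^2_{\ell^{2^*}(B_n)}\le Cn^\epsilon s\,a^U_x .$$
If $|y-x|>2R$, the walk from $y$ must cross $S(y)$ to reach $x$, so $h(y)\wedge s\le F(y)$. This proves (5). If $x\in S(y)$ and $s=1$, then $F(y)=1$, which proves the last claim. ∎

Let $\rho_\ell=\sup_{|y|>\ell}h_0(y)$. Suppose $h_0^U(y)\ge s$ for some $|y|>\ell$. By the maximum principle, $\{h_0^U\ge s\}$ contains a path from $y$ to $0$. On $\mathcal S_\ell$, (5) then forces $s\le Ca_0^U\ell^{-1/4}$. Since $K$ is arbitrary, letting $U\uparrow\mathbb Z^d$ gives
$$\|\rho_\ell\|_{L^p}\le C_p\,\ell^{-1/4}\qquad\text{for all }p<\infty.\tag{6}$$

### 3.4 The infinite volume limit

**Proposition 7.** *For finite $U\supset B_{\ell+1}$ and all $p<\infty$,*
$$\|\phi_U(0)-\phi_{B_\ell}(0)\|_{L^p}\le C_p\,\ell^{-1/8}.$$

*Proof.* Write $B=B_\ell$ and $Y=\phi_U(0)-\phi_B(0)$, and drop the index $x=0$. The Markov property at the exit from $B$ gives
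$$0\le1-\gamma^U/\gamma^B\le\rho_\ell.\tag{7}$$

Along the flow of $\mathcal D^U$, the rank-one computation of Section 3.2, carried out in $B$, gives
$$\pi_B^t(0)=\frac{e^t}{1-(1-e^{-t})\gamma^U/\gamma^B}\sum_{e\text{ entering }B}\frac{W_e\,g_B(\overline e,0)}{u_t(\underline e)}.$$
Thus $\mathcal D^U\phi_B(0)=1+\gamma^U/\gamma^B-\bar h$, where $\bar h$ is an average of values of $h^U$ outside $B$. Since $\mathcal D^U\phi_U(0)=2$, we get $0\le\mathcal D^UY\le2\rho_\ell$.

Along the flow of $\mathcal D^B$, the total rate at $y$ has derivative $\mathcal Lh^B(y)$, and the off-diagonal rates are conjugated. Hence
$$\mathcal D^B\phi_U(0)=1-\frac1{\pi_U(0)}\sum_y\pi_U(y)\,\mathcal Lh^B(y)\,g_U(y,0).$$
The measure $\pi_U\mathcal Lh^B$ has total mass zero. It equals $-\pi_U(0)\gamma^B$ at $0$, vanishes on $B\setminus\{0\}$, and is non-negative elsewhere. So $\mathcal D^B\phi_U(0)\ge1+(\gamma^B/\gamma^U)(1-\rho_\ell)$, and $\mathcal D^BY\ge-\rho_\ell$.

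For an integer $p\ge1$, apply Theorem 2(i) in $U$ and in $B$:
$$\mathbb EY^{2p}=\mathbb E[\phi_U(0)Y^{2p-1}]-\mathbb E[\phi_B(0)Y^{2p-1}]\le(2p-1)\,\mathbb E\big[Y^{2p-2}(2\tau^U+\tau^B)\rho_\ell\big].$$
Hölder's inequality and (6) finish the proof. ∎

Thus $\phi_U(x)$ converges in every $L^p$ as $U\uparrow\mathbb Z^d$. The limit $\phi(x)$ does not depend on the exhaustion, so it is covariant under translations and coordinate reflections. Moreover $\pi=e^\phi$ is invariant for $\mathcal L$.

Define $\check W,z,a,\tau,\Lambda$ from $\pi$ as before. Lemmas 3 and 4, Theorem 2(iii) and the moment bounds pass to the limit. Lemmas 5 and 6 then hold for $U=\mathbb Z^d$ with the same proofs, approximating $h_x$ by hitting probabilities in finite sets. By Theorem 2, for smooth $F$ depending on finitely many coordinates and with bounded gradient,
$$\mathbb E[\phi(x)F(\phi)]=\mathbb E\Big[\tau_x\sum_y\big(h_x(y)+\check h_x(y)\big)\,\partial_yF(\phi)\Big].\tag{8}$$

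Put $m_x=\pi(x)W_x$, which is invariant for $\omega$. Given $\omega$, the variable $\pi_U(x)W_x$ does not depend on $(W_y)_{y\in U}$. By Kolmogorov's zero–one law, $m_x$ is a function of $\omega$ alone. This proves Theorem 1(i), except for uniqueness.

## 4. Homogenization of the time-changed walk

### 4.1 The killed walk

Set
$$\sigma_x=\tau_x\gamma_x,\qquad\mu_x=\pi(x)\sigma_x=\tau_xa_x,\qquad\mathbb Q=\mu_0\,\mathbb P .$$
Then $\mathbb Q$ is a probability equivalent to $\mathbb P$, and $\mu_0$ has all moments.

Let $\sigma_x^\ell$ and $\Lambda^\ell_x$ be the analogues of $\sigma_x$ and $\Lambda_x$ for $U=x+B_\ell$. By Proposition 7, (4), (6) and (7), for every $K$,
$$\mathbb P\big(|\sigma_x^\ell/\sigma_x-1|>\ell^{-1/10}\big)\le C_K\ell^{-K}.\tag{9}$$

For $T\ge1$, kill the process with generator $\mathcal L$ at rate $\sigma_x/T$. Let $\Pi_T(x,y)$ be the probability that, started from $x$, it is killed at $y$. This is the law of the walk with generator $\sigma^{-1}\mathcal L$ at an exponential time of mean $T$. Reversing paths gives
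$$\mu_x\Pi_T(x,y)=\mu_y\check\Pi_T(y,x).\tag{10}$$

**Lemma 8.** *Let $n\ge T^2$. With $\mathbb P$-probability at least $1-C_Kn^{-K}$, the walk from $0$ leaves $B_n$ alive with probability at most $e^{-n^{1/4}}$. The same holds for the reversed walk, and for either walk with $\sigma^\ell$ in place of $\sigma$, uniformly in $\ell$.*

*Proof.* Take $\epsilon=1/20$. We may assume that $\mathcal S_n$ holds and that $\Lambda,\Lambda^\ell\le n^\epsilon$ on $B_{2n}$. By Lemma 6 and (4), $\pi\sigma$ and $\pi\sigma^\ell$ are at least $cn^{-3\epsilon}$ on the shells of points of $B_n$. Each visit to such a shell therefore kills the walk with probability at least $cn^{-4\epsilon}/T$. Leaving $B_n$ requires at least $cn$ such visits. ∎

In particular, these walks are killed almost surely, and
$$\mathbb Q\Big[\sum_y\Pi_T(0,y)|y|^p\Big]\le C_pT^{2p}.\tag{11}$$
By (10) and translation invariance, every stationary field $\xi\ge0$ satisfies
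$$\mathbb Q[\Pi_T\xi(0)]=\mathbb Q[\check\Pi_T\xi(0)]=\mathbb Q[\xi(0)].\tag{12}$$

**Uniqueness in Theorem 1(i).** If $m'$ is another solution, $\xi=m'/m$ is harmonic for $\check W$. Hence $\check\Pi_1e^{-\xi}\ge e^{-\xi}$, and (12) forces equality. So $e^{-\xi}$ is harmonic as well. By strict convexity $\xi$ is constant in space, and by ergodicity it is deterministic.

**Plane waves.** For $k\in\mathbb R^d$, let
$$\chi(x)=e^{ik\cdot x},\qquad u=\Pi_T\chi,\qquad w_T(k)=u(0),\qquad q_T(k)=1-\mathbb Q[w_T(k)].$$
By symmetry $q_T(k)$ is real, and $u(x)=\chi(x)\,w_T(k)\circ\theta_x$. Define the stationary field
$$\mathcal E(x)=T\sum_{\underline e=x}z_e|\nabla_eu|^2+\mu_x|u(x)-\chi(x)|^2 .$$
From $T\mathcal Lu=\sigma(u-\chi)$ we obtain $(1-T\sigma^{-1}\mathcal L)(1-|u|^2)=\mathcal E/\mu$. As $|u|\le1$, this implies $\Pi_T(\mathcal E/\mu)\le1-|u|^2$. By (12),
$$\mathbb E\,\mathcal E(0)\le2\,\mathbb E[\mu_0\operatorname{Re}(1-w_T(k))]=2q_T(k).\tag{13}$$
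For $e=(0,e_j)$, the triangle inequality gives
$$|e^{ik_j}-1|^2\le3(\mu_0^{-1}+z_e^{-1}+\mu_{e_j}^{-1})(\mathcal E(0)+\mathcal E(e_j)).$$
Divide by the first bracket and take expectations. This yields
$$q_T(k)\ge c|k|^2\qquad(|k|\le1).\tag{14}$$

### 4.2 Concentration of the characteristic function

**Lemma 9.** *Let $\delta=1/(1000d)$. For all $K$, $T\ge1$ and $|k|\le1$,*
$$\operatorname{Var}_{\mathbb Q}w_T(k)\le C_K\big(T^{-\delta}q_T(k)+T^{-K}\big).$$

*Proof.* Fix $\epsilon$ small and $K$ large. We may assume that $T$ is large. Put $\ell=\lceil T^{1/(100d)}\rceil$ and $n=T^3$, and write $w=w_T(k)$, $q=q_T(k)$. A prime marks objects defined with $\sigma'=\sigma^\ell$ in place of $\sigma$. In particular $\mu'=\pi\sigma'$, and $g'$ is the Green function with killing rate $\sigma'/T$.

Below, $C_0$ depends only on $d$. We write $\xi\lesssim\zeta$ for $\xi\le CT^{C_0\epsilon}\zeta$, and $o_K$ for an error $O(T^{C_0-K/C_0})$.

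Let $\mathcal A$ be the event on which:

- $\mathcal S_n$ and the conclusions of Lemma 8 hold;
- $\Lambda,\Lambda^\ell\le T^\epsilon$ and $|\sigma'/\sigma-1|\le\ell^{-1/10}$ on $B_{2n}$.

Then $\mathbb P(\mathcal A^c)=o_K$. On $\mathcal A$, the quantities $z,a,\mu'$ and their inverses are $\lesssim1$ on the shells of points of $B_n$.

**Step 1: replacing $\sigma$ by $\sigma'$.** Given the trajectory $X$, the killing time has density $T^{-1}\sigma(X_t)e^{-I_t}$, where $I_t=T^{-1}\int_0^t\sigma(X_s)\,ds$. On $\mathcal A$, the two densities have ratio $1+O(\ell^{-1/10}\log^2T)$ until $X$ leaves $B_n$ or $I_t$ reaches $\log^2T$. The remaining mass is $o_K$ for both. Since $|\chi-1|^2=2\operatorname{Re}(1-\chi)$, on $\mathcal A$ we have
$$|w-w'|^2\lesssim\ell^{-1/5}\operatorname{Re}(1-w)+o_K,\qquad\operatorname{Re}(1-w')\le2\operatorname{Re}(1-w)+o_K.\tag{15}$$

Let $Q$ be the open cube bounded by a shell of $0$. Then $\pi(0)\gamma_0^{B_\ell}\le\pi(0)\gamma_0^Q\le\sum_{e\text{ entering }Q}z_e$. Lemma 5, used at all scales, therefore bounds $\mathbb E[(\mu'_0)^2]$ uniformly in large $\ell$. The proof of (13) applies to $\sigma'$, and with (15) it gives
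$$\mathbb E\,\mathcal E'(0)\le Cq+o_K.\tag{16}$$

**Step 2: the derivative in one weight.** Fix $e$ with $\underline e=0$. Only the $\sigma'_x$ with $x\in B_{\ell+1}$ depend on $W_e$. The resolvent identity gives
$$\partial_eu'(y)=g'(y,0)W_e\nabla_eu'+\sum_{x\in B_{\ell+1}}\Pi'_T(y,x)\,(\partial_e\log\sigma'_x)\,(\chi-u')(x).$$
By the matrix-tree theorem, $a_x^U$ and $\gamma_x^U$ are ratios of polynomials with non-negative coefficients and degree at most one in each weight. Their logarithmic derivatives are thus bounded by $1$, and (4) gives $|\partial_e\log\sigma'_x|\le C(\Lambda_x^\ell)^5$.

Let $p(y)$ be the probability that the primed walk from $y$ reaches $B_{\ell+1}$ alive. Then $|\partial_eu'(y)|\le p(y)\Theta$, where
$$\Theta=g'(0,0)W_e|\nabla_eu'|+C\sum_{x\in B_{\ell+1}}\Pi'_T(x,x)(\Lambda^\ell_x)^5|\chi-u'|(x).$$

The first term is always at most $2$. Indeed, if $b$ is the probability of never reaching $0$ alive from $\overline e$, then $|\nabla_eu'|\le2b$ and $g'(0,0)W_eb\le1$. By Lemma 8, all moments of $p(y)$ decay faster than any power of $|y|$ for $|y|>n$. So the event $\mathcal A^c$ and the points $y\notin B_n$ contribute $o_K$ to $\mathbb E\sum_y|\partial_eu'(y)|^2$.

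**Step 3: bound on $\Theta$.** Work on $\mathcal A$, and let $Z^2=|k|^2+\sum_{B_{2\ell}}\mathcal E'$. For $x\in B_{2\ell}$ and any $y$, we have $\Pi'_T(y,x)\le\sigma'_x/(T\gamma_x)\lesssim1/T$.

Let $x\in B_{\ell+1}$. By the definition of $\mathcal E'$,
$$\operatorname{osc}_{S(x)}u'\lesssim ZT^{-1/2},\qquad\max_{S(x)}|\chi-u'|\lesssim Z.$$
Also $\chi$ varies by at most $CZ$ on the cube enclosed by $S(x)$. The walk from $x$ is killed before reaching $S(x)$ with probability $\lesssim1/T$. Hence $u'(x)$ differs from the values of $u'$ on $S(x)$ by $\lesssim ZT^{-1/2}$, and $|\chi-u'|(x)\lesssim Z$. The sum in $\Theta$ is therefore $\lesssim\ell^dZ/T$.

For the first term of $\Theta$, stop the walk from $\overline e$ when it hits $0$, hits $S(0)$, or is killed. The first outcome contributes nothing to $\nabla_eu'$. The other two contribute their probabilities times quantities that are $\lesssim ZT^{-1/2}$ and $\lesssim Z$ respectively.

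After multiplication by $g'(0,0)W_e$, these two probabilities become expected numbers of excursions from $0$. The first number is at most the expected number of visits to $S(0)$, hence at most $\sum_{y\in S(0)}\pi(y)W_y/a_y\lesssim1$. The second is at most the probability of being killed inside the shell, which is $\lesssim1/T$. Altogether,
$$\Theta^2\lesssim\ell^{2d}Z^2/T.\tag{17}$$

**Step 4: bound on $p$.** We still work on $\mathcal A$. Since $p\le\sum_{x\in B_{\ell+1}}h_x$ and $d/(d-2)\le3$, (5) gives
$$\#\{y\in B_n:p(y)\ge T^{-1/4}\}\lesssim\ell^{4d}T^{3/4}.$$

Let $\Sigma=\bigcup_{x\in B_{\ell+1}}S(x)$. From $|y|>\ell+1+2R$, the walk must visit $\Sigma$ to reach $B_{\ell+1}$. For such $y$,
$$p(y)\le\sum_{x\in\Sigma}g'(y,x)(W_x+\sigma'_x/T).$$
By (10), $\sum_y\mu'_yg'(y,x)=T\pi(x)$. So the sum of $\mu'_yp(y)$ over these $y$ is $\lesssim\ell^dT$.

For $y\in B_n\setminus B_{2\ell}$ we have $p(y)\le\max_{S(y)}p\lesssim\sum_{S(y)}\mu'p$, and each point lies on a bounded number of shells. Thus $\sum_{B_n}p\lesssim\ell^dT$. Splitting at the level $T^{-1/4}$, we get
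$$\sum_{y\in B_n}p(y)^2\lesssim\ell^{4d}T^{3/4}.\tag{18}$$

**Step 5: conclusion.** By (14) and (16), $\mathbb EZ^2\le C\ell^dq+o_K$. By (2), translation invariance, (17) and (18),
$$\operatorname{Var}_{\mathbb P}w'\le C\sum_{\underline e=0}\mathbb E\sum_y|\partial_eu'(y)|^2\lesssim\ell^{7d}T^{-1/4}q+o_K.$$
Since $\mu_0\lesssim1$ on $\mathcal A$, (15) gives
$$\operatorname{Var}_{\mathbb Q}w\lesssim\big(\ell^{7d}T^{-1/4}+\ell^{-1/5}\big)q+o_K.$$
Choose $\epsilon$ small in terms of $d$. As $K$ is arbitrary, the lemma follows. ∎

### 4.3 Conclusion

**Proposition 10.** *Let $\beta=\delta/10$. There is a positive definite diagonal matrix $A$ such that, for every $M$, every power of two $T$ and every $k$ with $T|k|^2\le M$,*
$$\mathbb Q\Big|w_T(k)-\frac1{1+T\,k\cdot Ak}\Big|\le C_MT^{-\beta}.$$

*Proof.* We may assume that $T$ is large and $k\neq0$. Put $\lambda_T=1-q_T$ and $r_T=q_T/\lambda_T$.

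**A recursion.** The resolvent identity reads $2\Pi_{2T}=\Pi_T+\Pi_T\Pi_{2T}$. By (10), $\mathbb Q[\Pi_T\Pi_{2T}\chi(0)]=\mathbb Q[\overline{\check w_T}\,w_{2T}]$. Under $\mathbb Q$, $\check w_T$ has the law of $w_T$. Hence
$$2\lambda_{2T}=\lambda_T+\lambda_T\lambda_{2T}+c_T,$$
where $c_T$ is the covariance of $w_{2T}$ and $\check w_T$.

Suppose $T^{-6}\le|k|\le1$. Lemma 9 and (14) give $|c_T|\le CT^{-\delta}(q_T+q_{2T})$. If $\lambda_T$ is bounded below by a positive constant, then so is $\lambda_{2T}=(\lambda_T+c_T)/(2-\lambda_T)$ for large $T$. Dividing the recursion by $\lambda_T\lambda_{2T}$, we obtain in that case
$$r_{2T}=2r_T\big(1+O(T^{-\delta})\big).\tag{19}$$

**The matrix.** Define the positive definite matrix $A_T$ by
$$2T\,k\cdot A_Tk=\mathbb Q\Big[\sum_y\Pi_T(0,y)(k\cdot y)^2\Big].$$
It is diagonal by reflection symmetry. By (11), $|q_T-Tk\cdot A_Tk|\le C|k|^4T^8$ and $q_T\le C|k|^2T^4$. With (14), this gives
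$$r_T=T\,k\cdot A_Tk\,\big(1+O(T^{-2})\big)\qquad\text{for }|k|\le32\,T^{-5}.\tag{20}$$
Apply (19) and (20) with $|k|=T^{-5}$. We find $k\cdot A_{2T}k=k\cdot A_Tk\,(1+O(T^{-\delta}))$, uniformly in the direction of $k$. So along powers of two, $A_T$ converges at rate $T^{-\delta}$ to a positive definite limit $A$.

**Iteration.** Let $T_0$ be the largest power of two not exceeding $\min(T,|k|^{-1/5})$. Then $T_0\ge c_MT^{1/10}$. If $T_0<T$, then also $|k|\ge T_0^{-6}$. Use (20) at $T_0$, then (19) from $T_0$ to $T$. By induction, $r$ stays bounded in terms of $M$, and
$$r_T=T\,k\cdot Ak\,\big(1+O(T_0^{-\delta})\big).$$
This gives the required estimate for the mean $\lambda_T=1/(1+r_T)$. Lemma 9 bounds the fluctuation. ∎

Taking $M=1$, and using $|w_T|\le1$ when $T|k|^2>1$, we get for all $k\in\mathbb R^d$
$$\mathbb Q\big|1-w_T(k)-T\,k\cdot Ak\big|\le C\big(T^{-\beta}+T^2|k|^4\big).\tag{21}$$

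## 5. Limit theorem for the potential

*Proof of Theorem 1(ii).* Write $f_N=f(\cdot/N)$. We have $\log m_x=\phi(x)+\log W_x$, and the i.i.d. second term contributes a variance $O(N^{-2})$. It therefore suffices to study
$$\Phi_N(f)=N^{-1-d/2}\langle f_N,\phi\rangle .$$
In Steps 1 to 3 we assume $f=-\nabla\cdot A\nabla\psi$ with $\psi\in C_c^\infty$. Let $n\asymp N$ be such that $B_n$ contains the supports of $\psi_N$ and $f_N$.

**Step 1: an approximate solution.** Let $T\asymp N^{2-\beta}$ be a power of two, and set
$$v=\Pi_T\psi_N,\qquad \zeta=N^2T^{-1}(\psi_N-v)-f_N .$$
Write $\psi$ as a Fourier integral and apply (21) to each frequency. Uniformly in $x$,
$$\mathbb E[\mu_x|\zeta(x)|]\le C\big(N^2T^{-1-\beta}+TN^{-2}\big)\le CN^{-\beta/2}.\tag{22}$$

Let $\psi^0$ be a smooth cutoff with values in $[0,1]$, equal to $1$ near $0$ and supported in $[-1,1]^d$. Applying (22) to $\psi^0$ at $x=0$ gives
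$$N^2T^{-1}\,\mathbb Q[\Pi_T(0,B_N^c)]\le CN^{-\beta/2}.$$
For $x\notin B_{n+N}$ we have $\zeta(x)=-N^2T^{-1}\Pi_T\psi_N(x)$. By translation invariance, the last display bounds the sum of $\mathbb E[\mu_x|\zeta(x)|]$ over these $x$ by $CN^{d-\beta/2}$. Together with (22), this gives
$$\mathbb E\sum_{x\in\mathbb Z^d}\mu_x|\zeta(x)|\le CN^{d-\beta/2}.\tag{23}$$

**Step 2: convergence of the Green function.** Let
$$\Gamma_N=N^{-d-2}\sum_{x,y}f_N(x)f_N(y)\,\tau_xh_x(y).$$
We claim that $\Gamma_N\to\int f\psi$ in $L^1(\mathbb P)$.

Since $g(y,x)\sigma_x=\tau_xh_x(y)$, the resolvent identity gives $N^2v(y)=\sum_x\tau_xh_x(y)(f_N+\zeta)(x)$. The sum converges absolutely because $\psi_N$ has finite support. Thus
$$\Gamma_N=N^{-d}\langle f_N,v\rangle-N^{-d-2}\sum_x\tau_x\zeta(x)\langle f_N,h_x\rangle.\tag{24}$$

By (22), $\mathbb E[\mu_x|v-\psi_N|(x)]\to0$ uniformly in $x$. As $v$ is bounded and $\mu_0>0$, the same holds without the weight $\mu_x$. So the first term of (24) converges in $L^1$ to $\int f\psi$.

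On $\mathcal S_n$, integrate over $s$ the minimum of the bound (5) and of $|B_n|$. This gives
$$\sum_{y\in B_n}h_x(y)\le Cn^{2+\epsilon}a_x+C\,\mathbf 1_{\{|x|\le n+2R\}} .$$
By (23) and the bound $|\zeta|\le CN^\beta$, the second term of (24) has $L^1$ norm at most $C(N^{\epsilon-\beta/2}+N^{\beta-2})$ on $\mathcal S_n$. Take $\epsilon<\beta/2$. Finally $\|\Gamma_N\|_{L^2}\le CN^d$, so $\mathcal S_n^c$ contributes $o(1)$ when $K>2d$. The claim follows.

By time reversal, $\check\Gamma_N$ has the law of $\Gamma_N$, and so has the same limit.

**Step 3: Gaussian limit.** Let $\varphi_N$ be the characteristic function of $\Phi_N(f)$. By (8),
$$\varphi_N'(t)=-t\,\mathbb E\big[(\Gamma_N+\check\Gamma_N)e^{it\Phi_N(f)}\big]=-2t\Big(\int f\psi\Big)\varphi_N(t)+o(1),$$
locally uniformly in $t$. Hence $\varphi_N(t)\to\exp(-t^2\int f\psi)$, which is the announced limit.

**Step 4: general test functions.** Let $f\in C_c^\infty$ and $\psi=(-\nabla\cdot A\nabla)^{-1}f$. Then $|\nabla^j\psi(x)|\le C_j(1+|x|)^{2-d-j}$. Set
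$$f^r=-\nabla\cdot A\nabla\big(\psi\,\psi^0(\cdot/r)\big).$$
For large $r$, the difference $f^r-f$ is $O(r^{-d})$ and is supported in $[-r,r]^d$. By Lemma 4,
$$\limsup_{N\to\infty}\|\Phi_N(f)-\Phi_N(f^r)\|_{L^2}\le C\|f-f^r\|_{L^{2d/(d+2)}(\mathbb R^d)}\le Cr^{1-d/2}.$$
Step 3 applies to $f^r$, and its limiting variance tends to $2\int f\psi$ as $r\to\infty$. This concludes the proof. ∎

## Appendix

*Proof of (4).* By symmetry we may assume $a\ge\gamma$. The exponent $I(t)=a(e^t-1)+\gamma(e^{-t}-1)$ satisfies
$$2a(\cosh t-1)\le I(t)\le a(e^t-1)\le I(t)+\gamma .$$
Restricting the integral defining $\tau$ to $t\le1/\Lambda$ gives $\tau\ge c\Lambda^{-2}$. Splitting at $t=C(1+|\log a|)$ gives
$$\int_0^\infty\big(1+\log(a/\gamma)+2t\big)e^{-I(t)/2}\,dt\le C\Lambda^2 .$$
This bounds $\tau$. Since $|a\partial_aI|+|\gamma\partial_\gamma I|\le I+2\gamma$, it also gives $|a\partial_a\tau|+|\gamma\partial_\gamma\tau|\le C\Lambda^3$. ∎
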